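\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Cb}{\mathbf C}
\newcommand{\Sb}{\mathbf S}
\newcommand{\M}{\mathbf M}
\newcommand{\pp}{\mathbf p}
\newcommand{\E}{\hat{\mathbf E}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

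\title[Non-smooth singular strata mod$(q)$]{Non-smoothness of the Top Singular Stratum in Area-Minimizing Currents Mod$(q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The top singular stratum of an $m$-dimensional area-minimizing current mod$(q)$ is a $C^{1,\beta}$ submanifold of dimension $m-1$. In Euclidean space it is analytic if the codimension is one or if $q\le 4$. We show that in every codimension at least two: (i) it need not be smooth as soon as $q\ge5$ and $m\ge3$; (ii) it need not be $C^{1,\beta}$ for any given $\beta>2/Q$, when $Q\ge3$, $q\ge 2Q+1$ and $m\ge 2Q-1$. The proofs combine the absence of density gaps near open books with a degree argument and an almost monotone frequency function at the spine.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $T$ be an $m$-dimensional area-minimizing current mod$(q)$ in an open subset of $\R^{m+n}$, where $q\ge3$. Its \emph{top singular stratum} $\Sc(T)$ consists of the interior points at which some tangent cone is an \emph{open book}, that is, a non-planar sum of half-planes with a common boundary. After work of Taylor \cite{Tay} and White \cite{Wh} on small moduli, of Simon \cite{Sim} on cones of multiplicity one, and of \cite{DHMS,DHMSS,MW} on general moduli, De Lellis, Minter and Skorobogatova \cite{DMS} proved in every codimension that $\Sc(T)$ is an $(m-1)$-dimensional submanifold of class $C^{1,\beta}$, for some $\beta=\beta(q,m,n)>0$.

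The set $\Sc(T)$ is a free boundary, along which the sheets of $T$ balance one another. When these sheets are $C^{1,\alpha}$ manifolds with boundary, $\Sc(T)$ is real analytic by the theorems of Kinderlehrer--Nirenberg--Spruck \cite{KNS} and Krummel \cite{Kr1,Kr2}. This covers codimension one, by \cite{DHMSS,MW}, and the moduli $q\le4$, by \cite[Corollary 1.3]{DMS}. To our knowledge, it has remained open whether $\Sc(T)$ is smooth in general, and no example was known which limits its regularity. We answer this question in the negative. For $\lambda\notin\mathbb N$ we write $C^\lambda$ for $C^{\lfloor\lambda\rfloor,\lambda-\lfloor\lambda\rfloor}$.

\begin{theorem}\label{t:main}
Assume that $Q\ge2$, $q\ge 2Q+1$, $m\ge 2Q-1$ and $n\ge2$ are integers, and that $\lambda>1+\frac2Q$ is not an integer. Then there is an $m$-dimensional area-minimizing current $T$ mod$(q)$ in a ball of $\R^{m+n}$ centered at $0$, without boundary mod$(q)$ in that ball, such that
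\begin{itemize}
\item[(a)] $0\in\Sc(T)$, and the tangent cone at $0$ has one page of multiplicity $Q$ and $q-Q$ pages of multiplicity one;
\item[(b)] $\Sc(T)$ is not of class $C^\lambda$ in any neighborhood of $0$.
\end{itemize}
\end{theorem}

Theorem \ref{t:main} rests on the next result, by which regularity of $\Sc(T)$ forces fast convergence of $T$ to its tangent cone. Here $\E$ is the $L^2$ height excess, see \eqref{e:excess}.

\begin{theorem}\label{t:decay}
Let $T$ be area-minimizing mod$(q)$, and let $0\in \Sc(T)$ have a tangent cone $\Cb$ as in Theorem \ref{t:main}(a). Suppose that $\Sc(T)$ is of class $C^\lambda$ near $0$, where $1<\lambda<3$ and $\lambda\neq2$. Then $\E(T,\Cb,B_r)=O(r^{2\gamma})$ as $r\downarrow0$, for every $0<\gamma<\frac{\lambda-1}{2}$.
\end{theorem}

We will construct minimizers whose excess decays no faster than $r^{2\gamma}$, with $\gamma$ as close to $\frac1Q$ as we like. Together with the results recalled above, this determines the moduli for which the top stratum is always smooth.

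\begin{corollary}\label{c:main}
Let $m\ge3$ and $n\ge2$.
\begin{itemize}
\item[(a)] $\Sc(T)$ is $C^\infty$ for all $m$-dimensional area-minimizing currents $T$ mod$(q)$ in open subsets of $\R^{m+n}$ if and only if $q\le4$.
\item[(b)] If $q\ge7$ and $m\ge5$, then $\Sc(T)$ need not be $C^2$. More precisely, any H\"older exponent $\beta(q,m,n)$ valid for all $T$ satisfies $\beta\le 2/Q$, where $Q=\min\{\lfloor\frac{q-1}2\rfloor,\lfloor\frac{m+1}2\rfloor\}$.
\end{itemize}
\end{corollary}

\begin{remark}
The example in Theorem \ref{t:main} depends on $\lambda$. We do not prove that the threshold $1+\frac2Q$ is optimal. For $q\in\{5,6\}$ we rule out $C^{2,\alpha}$ regularity for every $\alpha>0$, but we do not decide whether $\Sc(T)$ is always $C^2$.
\end{remark}

\subsection{Structure of article}
The main idea which we take from \cite{DMS} is that the mod$(q)$ structure allows no gaps in the set of points of density $\frac q2$ near an open book, and that this leads to excess decay at each of those points. Thus every point of an $(m-1)$-dimensional manifold carries an unordered $q$-tuple of conormals, and degree theory can be applied to it. Section \ref{s:prelim} collects what we need from \cite{DMS}.

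In Section \ref{s:model} we produce minimizers in which a page of multiplicity $Q$ opens up, with slopes close to a small multiple of the roots of $w^Q+y_{Q-2}w^{Q-2}+\dots+y_0$. The comparison argument uses projections and Wirtinger's inequality, in the spirit of Morgan \cite{Mor}. In Section \ref{s:degree} we show that these $Q$ slopes must coincide at some point of the spine. The use of topologically non-trivial data to force branching at a boundary is due to Fleschler \cite{Fl}, whose example is the closest earlier work. There the boundary is prescribed and analytic, whereas here it is the unknown.

In Section \ref{s:frequency} we prove that the slow decay of the model persists at all scales. The tool is a version for open books of Almgren's frequency function \cite{Alm}. Like the planar frequency of Krummel--Wickramasekera \cite{KW}, it needs no center manifold. Theorem \ref{t:decay} is proved in Section \ref{s:blowup}, and the remaining statements in Section \ref{s:end}.

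\subsection{Notation}
We refer to \cite[4.2.26]{Fed} and \cite{DHMS} for currents mod$(q)$. A \emph{minimizer} in an open set is an area-minimizing representative mod$(q)$ with no boundary mod$(q)$ there. Its associated varifold is stationary and integral.
{\small
\begin{align*}
&B_r(x),\ T_{x,r} && \text{open ball; the image of $T$ under $x'\mapsto (x'-x)/r$}\\
&\vec T,\ \pp_{\vec T} && \text{the oriented tangent plane of $T$; the projection onto it}\\
&x^\top,\ x^\perp && \text{the components of $x$ tangent and normal to $T$}\\
&\dist(\Cb,\Cb') && \text{the Hausdorff distance of the supports of two cones in $\overline B_1$}\\
&\mathcal A_Q(\R^n) && \text{the space of unordered $Q$-tuples, see \cite{DS1}}
\end{align*}}

\section{Preliminaries}\label{s:prelim}

\subsection{Decay near open books}
By \cite[Proposition 2.3]{DMS}, an area-minimizing cone mod$(q)$ with an $(m-1)$-dimensional spine $V$ has the form
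\[
\Bb=\sum_jQ_j\cur{H_j},\qquad H_j=V+\R_{\ge0}\,e_j,\qquad 1\le Q_j<\frac q2,\qquad \sum_jQ_j=q,\qquad \sum_jQ_je_j=0.
\]
Here the $e_j\in V^\perp$ are distinct unit vectors, and the \emph{page} $H_j$ is oriented by $e_j\wedge\vec V$. For a closed set $\Sb$, or a current identified with its support, we put
\begin{equation}\label{e:excess}
\E(T,\Sb,B_r(x)):=r^{-m-2}\int_{B_r(x)}\dist^2(\cdot,\Sb)\,d\|T\|.
\end{equation}
In this section $\Bb$ is fixed, and all constants may depend on it.

\begin{assumption}\label{a:main}
For a sufficiently small $\eps_0=\eps_0(\Bb)>0$:
\begin{itemize}
\item[(i)] $T$ is a minimizer in $B_1$ and $\|T\|(B_1)\le(\frac q2+\frac14)\omega_m$;
\item[(ii)] $\spt T\cap B_1$ lies in the $\eps_0$-neighborhood of $\spt\Bb$, and near $\frac12e_j$ the current $T$ projects onto $H_j$ with multiplicity $Q_j$ mod$(q)$;
\item[(iii)] $\Sb=\bigcup_jK_j$, where the half-planes $K_j=V_\Sb+\R_{\ge0}f_j$ have a common boundary $V_\Sb$, the $f_j\in V_\Sb^\perp$ are unit vectors, and $\dist(K_j,H_j)\le\eps_0$.
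\end{itemize}
We set $\delta^2:=\E(T,\Sb,B_1)$ and write $x=(z,y)\in V_\Sb^\perp\times V_\Sb$.
\end{assumption}

\begin{theorem}[\cite{DMS}]\label{t:DMS}
There are $\theta,\beta,C>0$ such that the following holds under Assumption \ref{a:main}.
\begin{itemize}
\item[(a)] In $B_\theta$, the set $\Sc=\Sc(T)$ is the graph of a map $\xi$ from $V_\Sb$ to $V_\Sb^\perp$ with $\|\xi\|_{C^{1,\beta}}\le C\delta$. In $B_\theta\setminus\Sc$, $T$ is an area-minimizing integral current without boundary.
\item[(b)] At each $x\in\Sc\cap B_\theta$ there is a unique tangent cone $\Cb_x$. It is an open book with spine $T_x\Sc$, and
$\dist(\Cb_x,\Sb)\le C\delta$, $\dist(\Cb_x,\Cb_{x'})\le C\delta|x-x'|^\beta$.
\item[(c)] $\E(T,x+\Cb_x,B_r(x))\le C\delta^2r^{2\beta}$ for $x\in\Sc\cap B_\theta$ and $r\le\theta$.
\end{itemize}
\end{theorem}

This is \cite[Theorem 1.2 and Remark 1.4]{DMS}, with the estimates obtained in its proof in \cite[Section 9]{DMS}. Those estimates are written in terms of a two-sided excess, which also measures the distance from $\Sb$ to $\spt T$ away from the spine. In $B_{1/2}$ that term is at most $C\delta^2$. Indeed, by (ii) the projection of $\spt T$ covers the relevant part of each page. Moreover, the height over that part is at most $C\delta$, by the mean value inequality for the squared distance from a plane, which is subharmonic on $T$.

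\subsection{Splitting along the spine}
Let $\pi_j$ be the oriented plane containing $K_j$, and let $\pp_j$, $\pp_j^\perp$ be the associated projections. We use coordinates $(t,y)$ on $\pi_j$, where $t=x\cdot f_j$. For $x=(z,y)$ we put $\hat x:=(\xi(y),y)\in\Sc$.

\begin{lemma}\label{l:split}
After decreasing $\theta$, there is $\kappa\in(0,\frac12]$ such that under Assumption \ref{a:main} we have $T=\sum_jT_j$ and $\|T\|=\sum_j\|T_j\|$ in $B_\theta$, with the following properties.
\begin{itemize}
\item[(a)] $|\pp_j^\perp(x-\hat x)|\le C\delta\,(x-\hat x)\cdot f_j$ on $\spt T_j$, and $T_j$ projects with multiplicity $Q_j$ onto $\Omega_j:=\{t>\xi(y)\cdot f_j\}\subset\pi_j$.
\item[(b)] $\int|\vec T-\vec\pi_j|^2\,d\|T_j\|\le C\delta^2$ and $\int|\vec T-\vec\pi_j|^4\,d\|T_j\|\le C\delta^{2+2\kappa}$.
\item[(c)] At $x\in\Sc$, the blow-up of $T_j$ consists of $Q_j$ half-planes, counted with multiplicity. Their inward unit conormals $\nu_{j,l}(x)$ lie within $C\delta$ of $f_j$, and $\sum_l\cur{\nu_{j,l}}$ is continuous on $\Sc$.
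\item[(d)] The vectors $\nu_j:=\sum_l\nu_{j,l}$ satisfy $\sum_j\nu_j=0$, and
\[
\int\dv_{\vec T}X\,d\|T_j\|=-\int_\Sc X\cdot\nu_j\,d\Hc^{m-1}\qquad\text{for all }X\in C^1_c(B_\theta;\R^{m+n}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in\spt T\setminus\Sc$ and $\rho=|x-\hat x|$. Theorem \ref{t:DMS}(b),(c) and the monotonicity formula give $\E(T,\hat x+\Sb,B_{4\rho}(\hat x))\le C\delta^2$. By the lower density bound, in a ball $B_{c\rho}(x)$ the support of $T$ stays close to a single page $\hat x+K_j$. The mean value inequality bounds its height over that page by $C\delta\rho$. This proves the inequality in (a) for exactly one $j$, and defines $T_j$. By the constancy theorem, $T_j$ projects onto $\Omega_j$ with a constant multiplicity $n_j\equiv Q_j$ mod$(q)$. The mass bound gives $\sum_j|n_j|\le q$. Since $Q_j<\frac q2$ and $\sum_j Q_j=q$, we get $n_j=Q_j$.

In $B_{c\rho}(x)$, the current $T_j$ is an area-minimizing integral current of bounded mass ratio, of degree $Q_j$ and of height at most $C\delta\rho$. By compactness, its mass ratios in smaller balls are close to $Q_j$. Its oriented tilt-excess is then at most $C\delta^2$, by \cite[Theorem 2.10]{DMS}. By Almgren's approximation \cite[Theorem 2.4]{DS2}, in a smaller ball it agrees with a $Q_j$-valued graph of Lipschitz constant at most $C\delta^{2\kappa}$, up to a set of mass at most $C\delta^{2+2\kappa}\rho^m$. So the two integrals in (b) over that ball are bounded by $C\delta^2\rho^m$ and $C\delta^{2+2\kappa}\rho^m$. Summing over a Vitali cover, for which $\sum\rho^m\le C$, proves (b).

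By (a), the blow-up of $T_j$ at $x\in\Sc$ has total multiplicity at least $Q_j$. Equality holds because $\Cb_x$ has total multiplicity $q$. The bound on the conormals follows from Theorem \ref{t:DMS}(b). To see continuity at $x$, apply what we have just proved to $T_{x,r}$, with $\Cb_x$ in the role of both $\Bb$ and $\Sb$, and let $r\downarrow0$.

Stationarity of $\Cb_x$ gives $\sum_j\nu_j(x)=0$. Next, $T_j$ is stationary away from $\Sc$, and its mass in the $\rho$-neighborhood of $\Sc\cap B_r(x)$ is at most $C\rho r^{m-1}$ for $\rho\le r$. Cutting off near $\Sc$, we see that its first variation has total variation at most $Cr^{m-1}$ in $B_r(x)$. It therefore has a bounded density with respect to $\Hc^{m-1}$ on $\Sc$. Blowing up at Lebesgue points identifies that density with $-\nu_j$.
\end{proof}

\section{Minimizers near a branched book}\label{s:model}

\subsection{The model}
Fix $Q\ge2$ and $q\ge2Q+1$. In this section and the next, $k=Q-1$, $m=2k+1$ and $n=2$. We write points of $\R^{m+2}$ as $(z,y)=(s,w,y)\in\R\times\C\times\C^k$ and set $V=\{z=0\}$. With $p:=q-Q>Q$, define unit vectors of $\R\times\C=\R^3$ by
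\[
e_0=(1,0),\qquad e_j=\Big(-\frac Qp,\ \sqrt{1-\frac{Q^2}{p^2}}\;e^{2\pi ij/p}\Big),\quad 1\le j\le p.
\]
Then $Qe_0+\sum_{j\ge1}e_j=0$. Let $\Bb=Q\cur{H_0}+\sum_{j\ge1}\cur{H_j}$ be the corresponding book.

For $y=(y_0,\dots,y_{k-1})$, let $\eta_1(y),\dots,\eta_Q(y)$ be the roots of
\[
P_y(w)=w^Q+y_{k-1}w^{k-1}+\dots+y_1w+y_0 .
\]
Since $k-1=Q-2$, the roots sum to zero. Their product has modulus $|y_0|$, and hence
\begin{equation}\label{e:diam}
\max_{l,l'}|\eta_l(y)-\eta_{l'}(y)|\ge\max_l|\eta_l(y)|\ge|y_0|^{1/Q}.
\end{equation}
Let $D$ be the unit ball of $\C^k$, and put
\begin{gather*}
Z=\{(w,y):y\in D,\ P_y(w)=0\},\qquad G=\{(s,sw,y):0<s<1,\ (w,y)\in Z\},\\
\Phi_\eps(s,w,y)=(s,\eps w,y),\qquad \pp(s,w,y)=(s,y).
\end{gather*}
We orient $G$ by $\partial_s$ and the complex orientation of $Z$, and consider
\[
R_\eps:=(\Phi_\eps)_\sharp\cur G+\sum_{j\ge1}\cur{[0,e_j]\times D}.
\]
The boundary of $R_\eps$ contains the spine with multiplicity $q$. Thus its boundary mod$(q)$ is supported outside $B_1$. Let $T_\eps$ be a representative of least mass among the chains mod$(q)$ with the same boundary as $R_\eps$. It is supported in the convex hull of that boundary, and it is a minimizer in $B_1$.

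\begin{proposition}\label{p:model}
As $\eps\downarrow0$:
\begin{itemize}
\item[(a)] $T_\eps\to\Bb$ mod$(q)$ and $\|T_\eps\|\rightharpoonup\|\Bb\|$ in $B_1$; in particular, $\Bb$ is area-minimizing;
\item[(b)] $\E(T_\eps,\Bb,B_1)\le C\eps^2$;
\item[(c)] $\liminf\|T_\eps\|(\Phi_\eps(U))\ge|\pp(U\cap G)|$ for every bounded open $U\subset\{0<s<1,\ y\in D\}$.
\end{itemize}
\end{proposition}

\subsection{One-dimensional slices}
For $y\in D$, let $a_1,\dots,a_q\in\R^3$ be the points $(1,\eps\eta_l(y))$, $1\le l\le Q$, followed by $e_1,\dots,e_p$. The slice of $R_\eps$ at $y$ is the sum of the segments $[0,a_l]$. We set
\[
L(y)=\sum_l|a_l|,\qquad d_y(z)=\min\Big\{1,\ \dist\Big(z,\bigcup_l[0,a_l]\Big)\Big\}.
\]

\begin{lemma}\label{l:slice}
There are $C_1,C,c>0$ such that the following holds for small $\eps$. Let $R$ be a compactly supported rectifiable $1$-chain mod$(q)$ in $\R^3$ with $\partial R=\sum_l\cur{a_l}$, and put $\mathfrak d:=\M(R)-L(y)+C_1\eps^4$. Then
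\[
c\int d_y^2\,d\|R\|\le\mathfrak d.
\]
If moreover $\mathfrak d\le c$, then for all $l\le Q$ and $s\in(C\sqrt{\mathfrak d},1]$ there is a point $(s,w)\in\spt R$ with $|w-\eps s\eta_l(y)|\le C\sqrt{\mathfrak d}$.
\end{lemma}

\begin{proof}
Let $g=1-c\,d_y^2\ge\frac12$. By the approximation theorem \cite[4.2.20, 4.2.26]{Fed}, $R$ differs by arbitrarily small mass from a finite graph of $C^1$ arcs which has the same boundary and lies in an arbitrarily small neighborhood of $\spt R$. So it suffices to treat such a graph.

Suppose that the graph contains a loop, and add $t$ times this loop. As a function of the real variable $t$, the quantity $\int g\,d\|R\|$ is $q$-periodic. It is concave between consecutive values of $t$ at which a coefficient on the loop vanishes mod$(q)$. Its minimum is therefore attained at one of these values, and they are integers. Repeating this step, we obtain a forest inside the graph, with the same boundary and no greater weighted mass.

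The number of points $a_l$ on each component is divisible by $q$, so one tree contains them all. An edge which separates $h$ of them from the others has multiplicity $\min\{h,q-h\}$. Choose a vertex $b$ such that each branch issuing from $b$ contains at most $\frac q2$ of the $a_l$. The paths $\gamma_l$ from $b$ to $a_l$ then satisfy
\begin{equation}\label{e:paths}
\sum_l\int_{\gamma_l}g\le\int g\,d\|R\|=\M(R)-c\int d_y^2\,d\|R\|.
\end{equation}

Let $L_l$ be the length of $\gamma_l$. If $\sum_lL_l>4q$, the left-hand side of \eqref{e:paths} exceeds $L(y)+1$, and there is nothing more to prove. Otherwise set $v_l=a_l/|a_l|$ and
\[
\Delta:=\sum_l\big(L_l-v_l\cdot(a_l-b)\big)=\frac12\sum_l\int_{\gamma_l}|\dot\gamma_l-v_l|^2 .
\]
Integrating from the endpoint $a_l$, we get $|\gamma_l(L_l-t)-(a_l-tv_l)|\le C\sqrt\Delta$ for $0\le t\le L_l$. In particular $b$ lies within $C\sqrt\Delta$ of both $\R e_1$ and $\R e_2$, so $|b|\le C\sqrt\Delta$. It follows that $\gamma_l$ lies within $C\sqrt\Delta$ of $[0,a_l]$. Since $\sum_l\eta_l=0$, we have $|\sum_lv_l|\le C\eps^2$. Hence, for small $c$,
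\[
\sum_l\int_{\gamma_l}g\ \ge\ L(y)+\Delta-C\eps^2\sqrt\Delta-Cc\Delta\ \ge\ L(y)+\frac\Delta2-C_1\eps^4 .
\]
With \eqref{e:paths} this gives $c\int d_y^2\,d\|R\|+\frac\Delta2\le\mathfrak d$. Finally, for $l\le Q$ the path $\gamma_l$ crosses every level $s\in(|b|,1]$, which gives the required point.
\end{proof}

\subsection{Proof of Proposition \ref{p:model}}
For $0\le l<k$, let $\Pi_l:\R^{m+2}\to\R^m$ be the projection which forgets the complex coordinate $y_l$. The equation $P_y(w)=0$ determines $y_l$ from the other variables whenever $w\ne0$. So forgetting $y_l$ is injective on $Z$ up to a null set. Let $A_l$ be the volume of its image, and put $A=\sum_lA_l$.

The slice $\Phi_\eps(G)\cap\{s=\mathrm{const}\}$ is a complex hypersurface. Its volume form is the sum of the volume forms of its $k+1$ complex coordinate projections. The point $(s,\eps sw,y)$ moves with speed $\sqrt{1+\eps^2|w|^2}$ as $s$ varies. Therefore
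\begin{equation}\label{e:upper}
\M(T_\eps)\le\M(R_\eps)\le\int_DL(y)\,dy+\frac{\eps^2}3A+C\eps^4 .
\end{equation}

For a lower bound, let $J_l$ be the Jacobian of $\Pi_l$ on the tangent plane of $T_\eps$, and let $J$ be the coarea factor of the map $(z,y)\mapsto y$ on that plane. We claim that
\begin{equation}\label{e:wirt}
J+\sum_lJ_l\le1 .
\end{equation}
Let $\mathbf n$ be the unit normal $2$-vector, and choose a unit tangent vector $e\in\R^3\times\{0\}$. Then $J_l$ is the modulus of the area form of the $y_l$-plane evaluated on $\mathbf n$. Likewise $J$ is the modulus of the area form of $e^\perp\cap\R^3$ evaluated on $\mathbf n$. These $k+1$ planes are mutually orthogonal, so \eqref{e:wirt} is Wirtinger's inequality for a suitable choice of their orientations.

A compactly supported $m$-cycle mod$(q)$ in $\R^m$ vanishes. Thus $(\Pi_l)_\sharp T_\eps\equiv(\Pi_l)_\sharp R_\eps$. The flat pages project to null sets, so the latter chain has multiplicity $\pm1$ on a set of volume $\eps^2A_l/3$. Hence $\int J_l\,d\|T_\eps\|\ge\eps^2A_l/3$. Let $T_{\eps,y}$ be the slice of $T_\eps$ at $y$. By \eqref{e:upper}, \eqref{e:wirt} and the coarea formula,
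\[
\int_D\M(T_{\eps,y})\,dy=\int J\,d\|T_\eps\|\le\int_DL(y)\,dy+C\eps^4 .
\]
Lemma \ref{l:slice} applies to $T_{\eps,y}$ for a.e.\ $y\in D$, and the resulting numbers $\mathfrak d(y)\ge0$ satisfy $\int_D\mathfrak d\le C\eps^4$. Using \eqref{e:upper} once more, we obtain
\[
\int d_y^2(z)\,J\,d\|T_\eps\|\le C\eps^4,\qquad\int(1-J)\,d\|T_\eps\|\le C\eps^2 .
\]
So $\int d_y^2(z)\,d\|T_\eps\|\le C\eps^2$. This gives (b), because $\spt R_\eps$ lies within $C\eps$ of $\spt \Bb$.

It also shows that any subsequential limit of $T_\eps$ is supported in the truncated book $\spt R_0$. The limit has the same boundary as $R_0$, so it equals $R_0$ by the constancy theorem. The masses converge by \eqref{e:upper} and lower semicontinuity. This proves (a).

For (c), note that $\mathfrak d(y)\le\eps^3$ outside a set of measure $C\eps$. Let $K\subset U\cap G$ be compact and let $\eps$ be small. By Lemma \ref{l:slice}, each $(s,y)\in\pp(K)$ with $\mathfrak d(y)\le\eps^3$ is the projection of a point of $\spt T_\eps\cap\Phi_\eps(U)$. The density of $T_\eps$ is at least one at every such point. Hence $\|T_\eps\|(\Phi_\eps(U))\ge|\pp(K)|-C\eps$, and (c) follows. \qed

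\section{Existence of collapsed points}\label{s:degree}

By Proposition \ref{p:model} and the lower density bound, $(T_\eps)_{0,1/2}$ satisfies Assumption \ref{a:main} for small $\eps$, with $\Sb=\spt\Bb$ and $\delta\le C\eps$. So over a fixed ball $D_0\subset D$ centered at $0$, the set $\Sc(T_\eps)$ is the graph of a map $\xi_\eps=(\xi_\eps^s,\xi_\eps^w)$ with $\|\xi_\eps\|_{C^{1,\beta}}\le C\eps$. From now on $\eps$ runs along a sequence tending to zero, and we pass to subsequences freely.

\begin{proposition}\label{p:collapsed}
There are points $x_\eps\in\Sc(T_\eps)$ with $x_\eps\to0$ at which the tangent cone has one page of multiplicity $Q$ and $q-Q$ pages of multiplicity one.
\end{proposition}

\begin{proof}
Let $y\in D_0$ and $x=(\xi_\eps(y),y)$. Each of the $Q$ half-planes of $\Cb_x$ near $H_0$ equals $T_x\Sc+\R_{\ge0}(1,\eps a,0)$ for a unique $a\in\C$, and $|a|\le C$. Let $\sigma_\eps(y)\in\mathcal A_Q(\C)$ be the $Q$-tuple of these slopes. By Lemma \ref{l:split}(c), $\sigma_\eps$ is continuous. By Theorem \ref{t:DMS}(a),(b), the sets $\spt\sigma_\eps(y)$ are equicontinuous in $y$ for the Hausdorff distance. We may thus assume that they converge uniformly to sets $\Lambda(y)$, each with at most $Q$ elements. We may also assume that $\xi^w_\eps/\eps\to\zeta$ in $C^1$.

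\medskip
\textbf{Step 1: $\Lambda(y)$ is the set of roots of $P_y$.} Fix $y\in D_0$ and a small $r$, and let
$\omega=\{(s,y'):\frac r4<s<\frac r2,\ |y'-y|<\frac r2\}$. Fix $M$ with $G\subset\{|w|<M\}$. Let $U$ be the set of $(s,w,y')$ such that $(s,y')\in\omega$, $|w|<M$, and
\[
\min_{a\in\Lambda(y)}\big|w-\zeta(y)-D\zeta(y)(y'-y)-sa\big|>r^{1+\beta/2}.
\]
For small $\eps$, the set $\Phi_\eps(U)$ lies in $B_r(x)$, at distance at least $\frac\eps2r^{1+\beta/2}$ from $x+\Cb_x$. Theorem \ref{t:DMS}(c) and Proposition \ref{p:model}(c) give $|\pp(U\cap G)|\le Cr^{m+\beta}$, which is less than $|\omega|$. Hence there is $(s,y')\in\omega$ such that, for every $l$,
\[
\min_{a\in\Lambda(y)}\big|s\eta_l(y')-\zeta(y)-D\zeta(y)(y'-y)-sa\big|\le r^{1+\beta/2}.
\]
Letting $r\downarrow0$ gives $\zeta(y)=0$. Since $y$ is arbitrary, $D\zeta=0$ as well. Dividing by $s$ and letting $r\downarrow0$ again, we find $\eta_l(y)\in\Lambda(y)$ for all $l$. This proves the claim when the roots are distinct, because $\Lambda(y)$ has at most $Q$ elements. Such $y$ are dense, so the claim holds everywhere by continuity.

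\medskip
\textbf{Step 2: $\sigma_\eps\to\sum_l\cur{\eta_l}$ locally uniformly.} Fix $y$, and choose small disjoint discs around the distinct roots of $P_y$. By Step 1 there is a ball $D'$ around $y$ such that, for small $\eps$ and all $y'\in D'$, the roots of $P_{y'}$ and the points of $\sigma_\eps(y')$ lie in these discs. By continuity, the number of points of $\sigma_\eps(y')$ in each disc is independent of $y'\in D'$, and the same is true for the roots. At a point $y'$ with distinct roots the two counts agree for small $\eps$, by Step 1. This proves the claim.

\medskip
\textbf{Step 3: conclusion.} Subtract from $\sigma_\eps(y)$ its barycenter. The resulting $Q$-tuple is the set of roots of $P_{c_\eps(y)}$ for a unique $c_\eps(y)\in\C^k$. The map $c_\eps$ is continuous, and by Step 2 it converges locally uniformly to the identity. By Brouwer degree, there are $y_\eps\to0$ with $c_\eps(y_\eps)=0$. At $x_\eps=(\xi_\eps(y_\eps),y_\eps)$ all $Q$ slopes coincide. The other pages have multiplicity one, by Lemma \ref{l:split}(c).
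\end{proof}

\section{Frequency estimates at the spine}\label{s:frequency}

\subsection{Variational identities}

\begin{assumption}\label{a:freq}
$T$ is a minimizer, $0\in\Sc(T)$, and the tangent cone at $0$ is $\Cb=\sum_jQ_j\cur{K_j}$. For every $r\le r_1$, Assumption \ref{a:main} holds for $T_{0,r}$ and $\Sb=\spt\Cb$.
\end{assumption}

In particular, $\sum_jQ_jf_j=0$. Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and let $\phi(t)=\int_t^\infty\tau\chi(\tau)\,d\tau$. Define
\begin{align*}
H(r)&:=r^{-m-2}\int\chi\Big(\frac{|x|}r\Big)\dist^2(x,\Cb)\,d\|T\|,\\
W(r)&:=r^{-m}\int\phi\Big(\frac{|x|}r\Big)\,d\|T\|-\int\phi(|x|)\,d\|\Cb\|,
\end{align*}
and $N:=W/H$ where $H>0$. Testing stationarity with $\phi(|x|/r)\,x$ gives
\begin{equation}\label{e:mono}
rW'(r)=r^{-m-2}\int\chi\Big(\frac{|x|}r\Big)|x^\perp|^2\,d\|T\|.
\end{equation}
Since $W(0+)=0$, we have $W\ge0$.

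\begin{lemma}\label{l:freq}
There are $K\ge1$ and $c,C>0$, depending only on $\Bb$, with the following property. Under Assumption \ref{a:freq}, suppose that $Kr\le r_1$, $H(r)>0$ and $\mathfrak e(r):=H(Kr)^{1+\kappa}/H(r)\le c$. Then
\[
\Big|\frac{rH'(r)}{H(r)}-4N(r)\Big|\le C\mathfrak e(r),\qquad rN'(r)\ge-C\mathfrak e(r)\,(1+N(r))^2 .
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Take $K=8/\theta$ and apply Theorem \ref{t:DMS} and Lemma \ref{l:split} in $B_{K/2}$. Their conclusions then hold in $B_2$ with $\delta^2=H(K)$, after changing the constants. We write $\approx$ for equality up to an error of at most $C\delta^{2+2\kappa}$; recall that $\kappa\le\frac12$. On $\spt T_j$ put $u(x)=\pp_j^\perp x$, so that $u\cdot x=|u|^2$. In $B_2$ we have $|u|\le C\delta$ and $|x^\perp|\le|u|+C|\vec T-\vec\pi_j|$. Let
\[
\tilde H=\int\chi|u|^2\,d\|T\|,\qquad I=-\int\chi\,u\cdot x^\perp\,d\|T\|,
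\]
where $\chi$, $\chi'$ and $\phi$ are evaluated at $|x|$ unless stated otherwise.

By Lemma \ref{l:split}(a), $|u|=\dist(\cdot,\Cb)$ outside the $C\delta$-neighborhood of $\Sc$. That neighborhood has mass at most $C\delta$, and both functions are at most $C\delta$ there. Therefore
\begin{equation}\label{e:H}
H(1)\approx\tilde H,\qquad H'(1)\approx-\int\big((m+2)\chi+|x|\chi'\big)|u|^2\,d\|T\|.
\end{equation}

\medskip
\textbf{Step 1: $H'(1)\approx2I$.} On $T_j$ take $X=\chi|u|^2x$. Then
\[
\dv_{\vec T}X=\big((m+2)\chi+|x|\chi'\big)|u|^2-2\chi\,u\cdot x^\perp-\frac{\chi'}{|x|}|u|^2|x^\perp|^2 .
\]
The last term integrates to $O(\delta^4)$ by Lemma \ref{l:split}(b). A point $x\in\Sc$ lies within $C\delta$ of the linear space $T_x\Sc$, so $|x\cdot\nu_j|\le C\delta$. The boundary term in Lemma \ref{l:split}(d) is thus $O(\delta^3)$. The claim follows from \eqref{e:H}.

\medskip
\textbf{Step 2: $2W(1)\approx I$.} On $T_j$ take $X=\phi\,\pp_j^\perp x$. Then
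\[
\dv_{\vec T}X=\phi\,\tr(\pp_{\vec T}\,\pp_j^\perp)-\chi|u|^2+\chi\,u\cdot x^\perp .
\]
At $x=(\xi,y)\in\Sc$ we have $\pp_j^\perp x=\xi-(\xi\cdot f_j)f_j$. Each $\nu_{j,l}$ is a unit vector within $C\delta$ of $f_j$, so $f_j\cdot\nu_j=Q_j+O(\delta^2)$. The two balancing conditions now give
\[
\sum_j\pp_j^\perp x\cdot\nu_j=\xi\cdot\sum_j\nu_j-\xi\cdot\sum_jQ_jf_j+O(\delta^3)=O(\delta^3).
\]
Summing Lemma \ref{l:split}(d) over $j$, we obtain $\sum_j\int\phi\,\tr(\pp_{\vec T}\,\pp_j^\perp)\,d\|T_j\|\approx\tilde H+I$. In terms of principal angles one checks that
\[
1-\langle\vec T,\vec\pi_j\rangle=\tfrac12\tr(\pp_{\vec T}\,\pp_j^\perp)+O(|\vec T-\vec\pi_j|^4).
\]
Hence, by Lemma \ref{l:split}(b),
\begin{equation}\label{e:tilt}
\sum_j\int\phi\,\big(1-\langle\vec T,\vec\pi_j\rangle\big)\,d\|T_j\|\approx\tfrac12(\tilde H+I).
\end{equation}
Next, $\phi(|x|)=\phi(|\pp_jx|)-\frac12\chi(|x|)|u|^2+O(|u|^4)$. So Lemma \ref{l:split}(a),(b) gives
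\begin{equation}\label{e:proj}
\sum_j\int\phi\,\langle\vec T,\vec\pi_j\rangle\,d\|T_j\|\approx\sum_jQ_j\int_{\Omega_j}\phi-\tfrac12\tilde H .
\end{equation}
Since $\phi(|(t,y)|)=\phi(|y|)+O(t^2)$,
\[
\int_{\Omega_j}\phi=\int_{K_j}\phi-\int_{V_\Sb}\phi(|y|)\,\xi(y)\cdot f_j\,dy+O(\delta^3).
\]
The terms linear in $\xi$ cancel in \eqref{e:proj}, because $\sum_jQ_jf_j=0$. Adding \eqref{e:tilt} and \eqref{e:proj} proves the claim.

\medskip
\textbf{Step 3: conclusion.} Dividing by $H(1)$, Steps 1 and 2 give $I/H=2N+O(\mathfrak e)$ and $H'/H=4N+O(\mathfrak e)$. The latter is the first assertion. By \eqref{e:mono} and the Cauchy--Schwarz inequality, $I^2\le\tilde H\,W'(1)$. Also $\tilde H=(1+O(\mathfrak e))H$. Therefore
\[
N'=\frac{W'}H-N\frac{H'}H\ge\frac{(2N+O(\mathfrak e))^2}{1+C\mathfrak e}-N(4N+C\mathfrak e)\ge-C\mathfrak e\,(1+N)^2.\qedhere
\]
\end{proof}

\subsection{Persistence of slow decay}
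We return to the currents $T_\eps$. Let $\Cb_\eps$ be the tangent cone at the point $x_\eps$ of Proposition \ref{p:collapsed}.

\begin{proposition}\label{p:slow}
Let $\gamma>\frac1Q$. If $\eps$ is small, there is $c_\eps>0$ such that $\E(T_\eps,x_\eps+\Cb_\eps,B_r(x_\eps))\ge c_\eps r^{2\gamma}$ for all small $r$.
\end{proposition}

\begin{proof}
There is a radius $r_1$, independent of $\eps$, for which the translate of $T_\eps$ by $-x_\eps$ satisfies Assumption \ref{a:freq}. Indeed, Assumption \ref{a:main}(i) follows from Proposition \ref{p:model}(a) and the monotonicity formula, (ii) from Lemma \ref{l:split}(a), and (iii) from Theorem \ref{t:DMS}(b). Let $H$, $N$ and $\mathfrak e$ refer to this current. Theorem \ref{t:DMS}(c) gives
\begin{equation}\label{e:up}
H(r)\le C\eps^2r^{2\beta}\qquad\text{for }r\le r_1 .
\end{equation}

We claim that, with $c>0$ independent of $r$,
\begin{equation}\label{e:low}
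\liminf_{\eps\to0}\eps^{-2}H(r)\ge c\,r^{2/Q}\qquad\text{for each fixed }r\le r_1.
\end{equation}
The multiple page of $x_\eps+\Cb_\eps$ lies in a graph $\{w=\eps\ell_\eps(s,y)\}$, where the affine maps $\ell_\eps$ are bounded. We may assume that they converge to some $\ell$. Let $\omega=\{\frac r8<s<\frac r4,\ |y|<\frac r4,\ |y_0|>\frac r8\}$ and
\[
U=\Big\{(s,w,y):(s,y)\in\omega,\ |w|<M,\ |w-\ell(s,y)|>\tfrac13\big(\tfrac r8\big)^{1+1/Q}\Big\},
\]
with $M$ as in Section \ref{s:degree}. By \eqref{e:diam}, $\pp(U\cap G)=\omega$. For small $\eps$, the set $\Phi_\eps(U)$ lies in $B_{r/2}(x_\eps)$, at distance at least $c\,\eps r^{1+1/Q}$ from $x_\eps+\Cb_\eps$. So \eqref{e:low} follows from Proposition \ref{p:model}(c).

Fix $\gamma_1\in(\frac1Q,\gamma)$. By \eqref{e:up} and \eqref{e:low} there is $r_2<r_1/K$, independent of $\eps$, such that for small $\eps$
\[
\frac{H(r_1/K)}{H(r_2)}\le\Big(\frac{r_1}{Kr_2}\Big)^{2\gamma_1}.
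\]
Hence there is $r_*\in[r_2,r_1/K]$ with $r_*H'(r_*)\le2\gamma_1H(r_*)$. Since $r^{m+2}H(r)$ is non-decreasing, we also have $H(r_*)\ge c\,\eps^2$. From here on the constants may depend on $r_2$, but not on $\eps$.

Let $(\bar r,r_*]$ be the largest interval on which $H>0$ and $rH'<2\gamma H$. For $r$ in this interval we have $H(Kr)\le CH(r)$. This is clear if $Kr\le r_*$. Otherwise $H(Kr)\le C\eps^2\le CH(r_*)\le CH(r)$. By \eqref{e:up}, it follows that
\[
\mathfrak e(r)\le C(\eps r^\beta)^{2\kappa}\qquad\text{on }(\bar r,r_*].
\]
The first estimate of Lemma \ref{l:freq} shows that $N\le C$ on $(\bar r,r_*]$, and that $4N(r_*)\le2\gamma_1+C\eps^{2\kappa}$. Integrating the second estimate gives $N(r)\le N(r_*)+C\eps^{2\kappa}$. Using the first one again,
\[
\frac{rH'(r)}{H(r)}\le2\gamma_1+C\eps^{2\kappa}\le\gamma_1+\gamma\qquad\text{on }(\bar r,r_*],
\]
once $\eps$ is small. If $\bar r>0$, then $H(\bar r)>0$ and the interval extends beyond $\bar r$, which is impossible. So $\bar r=0$, and $H(r)\ge H(r_*)(r/r_*)^{2\gamma}$ for all $r\le r_*$. The excess dominates $H$, so the proposition follows.
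\end{proof}

\section{Final blow-up}\label{s:blowup}

\subsection{Unique continuation from the spine}

\begin{lemma}\label{l:uc}
Let $v:\{t>0\}\subset\R^m\to\mathcal A_Q(\R^n)$ be locally Dir-minimizing, and let $\beta>0$. Suppose that for every $R$ there is $C_R$ with
\[
\int_{B_\rho(y)\cap\{t>0\}}|v|^2\le C_R\,\rho^{m+2+2\beta}\qquad\text{for all }y\in B_R\cap\{t=0\},\ \rho\le1 .
\]
Then $v\equiv Q\cur0$.
\end{lemma}

\begin{proof}
Write $v=\sum_l\cur{v_l}$. By \cite[Section 3.1]{DS1}, for all $\varphi$ and $X$ compactly supported in $\{t>0\}$,
\begin{equation}\label{e:var}
\int\varphi|Dv|^2+\sum_lv_l\cdot Dv_l\,\nabla\varphi=0,\qquad
\int|Dv|^2\dv X-2\sum_lDv_l:Dv_l\,DX=0 .
\end{equation}
A covering argument shows that, locally, $\int_{\{t<\rho\}}|v|^2\le C\rho^{3+2\beta}$. The first identity yields a Caccioppoli inequality. Applying it on dyadic strips gives $\int_{\{t<\rho\}}|Dv|^2\le C\rho^{1+2\beta}$ locally. Thus the extension of $v$ by $Q\cur0$ belongs to $W^{1,2}_{\rm loc}(\R^m)$.

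Cutting off the test functions in $\{t<\rho\}$ produces errors $O(\rho^{2\beta})$. So the extension satisfies \eqref{e:var} for all $\varphi,X\in C_c^\infty(\R^m)$. The monotonicity of Almgren's frequency and the growth estimate \cite[Theorem 3.15, Corollary 3.18]{DS1} are derived from these two identities alone. They show that if $\int_{\partial B_r(a)}|v|^2$ is positive for some $r$, then it is positive for all smaller radii. Taking $a\in\{t<0\}$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t:decay}}
Write $\Cb=Q\cur{K_0}+\sum_{j\ge1}\cur{K_j}$. At all small scales, Assumption \ref{a:main} holds with $\Bb=\Cb$ and $\Sb=\spt\Cb$. Put $\sigma=\frac{\lambda-1}2\in(0,1)$.

\medskip
\textbf{Step 1: estimates along the spine.} We claim that, for $x=(\xi(y),y)\in\Sc$ near $0$,
\begin{equation}\label{e:cauchy}
|\xi(y)|\le C|x|^{1+\sigma},\qquad\dist(\Cb_x,\Cb)\le C|x|^\sigma .
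\end{equation}
The first bound holds because $\xi\in C^\lambda$, $\xi(0)=0$ and $D\xi(0)=0$. For the same reason, $T_x\Sc$ lies within $C|x|^\sigma$ of the spine of $\Cb$. It remains to estimate the conormals.

For $j\ge1$ the current $T_j$ has multiplicity one. Apply Allard's interior theorem in the balls used to prove Lemma \ref{l:split}. Together with Theorem \ref{t:DMS}(b),(c), it shows that $T_j$ is a minimal graph over $\Omega_j$ of class $C^{1,\beta}$ up to $\Sc$. The domain and the boundary values are of class $C^\lambda$. By the boundary Schauder theory for the minimal surface system (see \cite{Morrey}, and \cite{DuS} for $\lambda<2$), the graph is $C^\lambda$ up to $\Sc$. Hence the $\nu_j$ with $j\ge1$, and their sum $F$, are of class $C^{\lambda-1}$ on $\Sc$.

By Lemma \ref{l:split}(d), $\sum_l\nu_{0,l}=-F$. Since the $\nu_{0,l}$ are unit vectors,
\begin{equation}\label{e:key}
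\sum_{l<l'}|\nu_{0,l}-\nu_{0,l'}|^2=Q^2-|F|^2 .
\end{equation}
The right-hand side of \eqref{e:key} is a non-negative $C^{\lambda-1}$ function which vanishes at $0$. If $\lambda>2$, its differential vanishes at $0$ too. In both cases it is $O(|x|^{\lambda-1})=O(|x|^{2\sigma})$. So the $\nu_{0,l}$ lie within $C|x|^\sigma$ of their mean $-F/Q$. That mean lies within $C|x|^\sigma$ of $f_0$, and $|\nu_j-f_j|\le C|x|^\sigma$ for $j\ge1$. This proves \eqref{e:cauchy}.

\medskip
\textbf{Step 2: choice of scales.} Let $0<\gamma<\sigma$, and suppose that $\psi(r):=r^{-2\gamma}\E(T,\Cb,B_r)$ is unbounded as $r\downarrow0$. Fix a small $r_0$, and choose $r_i\downarrow0$ with $\psi(r_i)\ge\frac12\sup_{[r_i,r_0]}\psi\ge1$. Put $T^i=T_{0,r_i}$ and $\delta_i^2=\E(T^i,\Cb,B_1)$. Then $\delta_i\to0$, and
\[
r_i^\sigma=o(\delta_i),\qquad\E(T^i,\Cb,B_L)\le2L^{2\gamma}\delta_i^2\quad\text{for }1\le L\le r_0/r_i .
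\]
So on every fixed ball, Theorem \ref{t:DMS} and Lemma \ref{l:split} hold for $T^i$ with $\delta\le C\delta_i$.

\medskip
\textbf{Step 3: the limit.} We use Almgren's Lipschitz and harmonic approximation theorems \cite[Theorems 2.4 and 2.6]{DS2}. Along a subsequence, the Lipschitz approximations of $T^i_j$, divided by $\delta_i$, converge locally in $L^2$ on $\{t>0\}\subset\pi_j$. The limit $v_j$ is a locally Dir-minimizing $Q_j$-valued map. The heights are locally bounded by $C\delta_i$, and the non-graphical parts have vanishing mass. Hence
\[
\delta_i^{-2}\int\varphi(\pp_jx)\dist^2(x,\Cb)\,d\|T^i_j\|\to\int\varphi\,|v_j|^2\qquad\text{for all }\varphi\in C_c(\{t>0\}),
\]
where the integral on the left is taken over a large fixed ball.

Let $x\in\Sc(T^i)\cap B_R$ and $\rho\le1$. Theorem \ref{t:DMS}(c) gives
\[
\int_{B_\rho(x)}\dist^2(\cdot,x+\Cb_x)\,d\|T^i\|\le C_R\,\delta_i^2\rho^{m+2+2\beta}.
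\]
By \eqref{e:cauchy}, on bounded sets $x+\Cb_x$ lies within $Cr_i^\sigma=o(\delta_i)$ of $\Cb$. So each $v_j$ satisfies the hypothesis of Lemma \ref{l:uc}, and therefore vanishes.

Finally, the $\rho$-neighborhood of the spine contributes at most $C\rho\,\delta_i^2$ to $\E(T^i,\Cb,B_1)$, for fixed $\rho$ and large $i$. Letting $i\to\infty$ and then $\rho\downarrow0$, we get $\delta_i^{-2}\E(T^i,\Cb,B_1)\to0$. This contradicts the definition of $\delta_i$. \qed

\section{Proof of Theorem \ref{t:main} and Corollary \ref{c:main}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
Decreasing $\lambda$, we may assume that $1+\frac2Q<\lambda<3$ and $\lambda\ne2$. Choose $\frac1Q<\gamma<\gamma'<\frac{\lambda-1}2$.

Suppose first that $m=2Q-1$ and $n=2$. Take $\eps$ so small that Proposition \ref{p:slow} holds for $\gamma$, and let $T$ be the translate of $T_\eps$ by $-x_\eps$. Conclusion (a) is Proposition \ref{p:collapsed}. If $\Sc(T)$ were $C^\lambda$ near $0$, Theorem \ref{t:decay} would give $\E(T,\Cb_\eps,B_r)=O(r^{2\gamma'})$. This contradicts Proposition \ref{p:slow}, so (b) holds.

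In general, take the product of this current with $\R^{m-2Q+1}$ and include it in $\R^{m+n}$. The product is area-minimizing mod$(q)$ by slicing. The inclusion preserves minimality, because orthogonal projections do not increase mass. Near $0$, the top stratum of the new current is $\Sc(T)\times\R^{m-2Q+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
If $q\le4$, the bound $Q_j<\frac q2$ forces every page to have multiplicity one. By \cite[Corollary 1.3]{DMS}, near a point of $\Sc(T)$ the current consists of $C^{1,\beta}$ minimal sheets with common boundary $\Sc(T)$, and these are not all tangent to one plane. So $\Sc(T)$ is analytic by \cite{KNS,Kr2}. If $q\ge5$, Theorem \ref{t:main} with $Q=2$ shows that it need not be smooth. This proves (a). Part (b) is Theorem \ref{t:main} with the stated value of $Q$, which is at least $3$.
\end{proof}

\end{document}
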